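# The open Landau–Ginzburg mirror conjecture for the quintic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the genus-zero open FJRW invariants of the Fermat quintic defined by Tessler and Zhao. After the mirror map, the critical values of their potential are given by Walcher's solution of the inhomogeneous Picard–Fuchs equation at the Gepner point. This proves the open Landau–Ginzburg mirror conjecture and gives the open LG/CY correspondence for the quintic in genus zero. The positivity principle of Buryak, Clader and Tessler lets us express the invariants as curvature integrals, which we evaluate by a real wall-crossing argument.

## 1. Introduction

Put $t=u^2$, write $(a)_m=a(a+1)\cdots(a+m-1)$, and set $(-1)!!=1$. Define

$$
I_0=\sum_{m\ge0}\frac{(1/5)_m^5}{(5m)!}t^{5m},\qquad
I_1=\sum_{m\ge0}\frac{(2/5)_m^5}{(5m+1)!}t^{5m+1},\qquad
T=2\sum_{m\ge0}\frac{((2m-1)!!)^5}{(10m+3)!!}u^{10m+3}.
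$$

In the notation of [AL], $I_k^{\rm LG}=tI_k$ and $\mathcal T^{\rm LG}=-tT$.

### Previous results

Chiodo and Ruan [CR] proved the closed genus-zero LG/CY correspondence for the quintic. Walcher [Wa] predicted a mirror formula for the disk invariants of the real quintic, and Pandharipande, Solomon and Walcher [PSW] proved it. Walcher also continued this formula to the Landau–Ginzburg point, where it becomes $\mathcal T^{\rm LG}$ plus a closed period.

Aleshkin and Liu [AL, §2.3.3] formulated the resulting *open mirror conjecture*. It says that the disk potential of $(x_1^5+\dots+x_5^5,\mu_5)$, then still to be defined, equals $\mathcal T^{\rm LG}/I_0^{\rm LG}$ under the mirror map $\tau=I_1/I_0$.

Open FJRW theory was constructed for $x^r$ by Buryak, Clader and Tessler [BCT1, BCT2]. Gross, Kelly and Tessler [GKT1] constructed it, and proved mirror symmetry, for $x^r+y^s$. Tessler and Zhao [TZ1, TZ2] then defined invariants of the quintic with $5d-2$ boundary points of twist one. They proved that these vanish for even $d$. They conjectured that the remaining ones are nonzero and that their potential satisfies the correspondence of [AL]. The 2026 survey [GKT2] records that correspondence as a conjecture.

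### New results

Let $N_m$ be the Tessler–Zhao invariant with $10m+3$ boundary points. Its overall sign is an orientation convention, which we fix in §2.4. Put

$$
F(s)=\sum_{m\ge0}N_m\frac{s^{10m+3}}{(10m+3)!},\qquad \Phi(\tau,s)=\tau s+F(s).
$$

The term $\tau s$ corresponds to the disk with one interior and one boundary point.

**Theorem 1.** Let $\tau=I_1/I_0$ and $s=\dfrac{d(T/I_0)}{d\tau}=u+O(u^{11})$. Then

$$
F'(s)=-\tau,\qquad \Phi(\tau,s)=T/I_0 .
$$

Consequently $\Phi(\tau,\cdot)$ has two formal critical points $s_\pm=\pm\tau^{1/2}+\cdots$, and

$$
\Phi(\tau,s_-)=-\Phi(\tau,s_+)=\mathcal T^{\rm LG}/I_0^{\rm LG}.
$$

Thus the conjecture of [AL] holds, with its stated normalization. The disk potential it calls for is the critical value of the Tessler–Zhao potential.

**Corollary 2 (open LG/CY correspondence).** Let $F^{\rm CY}_{0,1}$ be the disk potential of the real quintic, written in the complex-structure coordinate $q=t^{-5}$, and let $I_0^{\rm CY}$ be the fundamental period. Then $I_0^{\rm CY}F_{0,1}^{\rm CY}$ continues analytically to

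$$
I_0^{\rm LG}\,\Phi(\tau,s_-)+\mathcal T_c,
$$

where $\mathcal T_c$ is the closed period of [AL, §2.3.3].

**Corollary 3.** For every $m\ge0$,

$$
N_m=-(10m+1)!\ \operatorname{Res}_{u=0}\frac{d\tau}{s^{10m+2}}.
$$

In particular $N_0=-2$ and $N_1=1141632/125$. If $[10m-3,10m+3]$ contains a prime, then $N_m\ne0$. This covers all $m\le 11$ and infinitely many other $m$.

We do not prove nonvanishing for every $m$.

### Method

The key idea of [BCT2] is that the real Witten bundle has positive sections, found by placing zeros on the boundary of the disk. These can be assembled coherently across Ramond nodes. We use this idea to show that $N_m$ is a sum over trees of curvature integrals with no boundary correction (§4). We then let marked points collide, which solves the equations of the tree sum (§5) in terms of explicit integrals (§6).

Collisions of marked points were used in closed theories by Bayer–Cadman [BC] and Ross–Ruan [RR]. Our interpolating spaces adapt the scaled curves of Ma'u–Woodward [MW]. Taking a critical value follows the treatment of superpotentials in [Fu] and [HW].

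## 2. Disks and the Witten bundle

### 2.1 Curves

We use four types of components, each with a flat coordinate $w$:

- the *plane* $\mathbb C$;
- the *half-plane* $\mathbb H=\{\operatorname{Im}w\ge0\}$;
- the *cylinder* $\mathbb C/\mathbb Z$;
- the *half-cylinder* $\mathbb H/\mathbb Z$.

We compactify them to spheres and disks. The *root* of a plane or half-plane is $w=\infty$. The root of a cylinder is $\operatorname{Im}w=-\infty$, and a half-cylinder has no root. The *end* of a cylinder or half-cylinder is the point $z=0$, where $z=e^{2\pi iw}$. Other marked points are *inputs*. Every marked point has a *twist* in $\{0,\dots,4\}$.

A *stable space* $U$ is the Deligne–Mumford space of marked spheres or disks of one type, with labelled inputs and fixed twists. A nodal curve in $U$ has a *base* component. This is the component containing the root or, for the half-cylinder type, the disk component nearest the end. Spheres on the path from the base to the end are cylinders. The remaining spheres are planes, and the remaining disks are half-planes. Each non-base component is attached to its parent by its root.

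A disk without boundary points can also degenerate by contracting its boundary. We regard a contracted boundary as a base half-cylinder with no inputs and with end of twist 4. Its smoothing parameter is real and nonnegative.

### 2.2 The Witten bundle

We recall the construction from [BCT1] and [BCT2, §2]. Let $C$ be a nodal genus-zero curve, doubled if it has boundary. Let $D$ be an effective divisor in its smooth locus with $\deg D\equiv3\pmod5$. For a marked curve, the coefficients of $D$ are the twists.

Take an orbifold line bundle $S$ with $S^5\cong\omega_C(-D)$, and put

$$
W^+=H^0(C,\omega_C\otimes S^{-1}).
$$

For disks we take real sections. Since $H^0(\omega_C(-D))=0$, we have $H^0(S)=0$. Hence $W^+$ forms a vector bundle of rank $(\deg D-3)/5$ in families, after adjoining fifth roots of the smoothing parameters. This holds even when points of $D$ collide.

On a smooth curve, sections have the form $p(w)f(w)^{-1/5}dw^{4/5}$, where $f$ cuts out $D$ and $p$ is a binary form of degree $(\deg D-8)/5$.

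A point of twist 4 is *Ramond*. Near it a section looks like $c\,(d\xi/\xi)^{4/5}$, and we call $c$ its *value*. On the boundary we use real fifth roots, so positivity of the value makes sense. This is the positivity defined by the grading in [BCT2].

The twists of half-nodes are determined by the degree congruence on each component. At a node, either they sum to 3 (a *Neveu–Schwarz* or NS node) or both equal 4 (a Ramond node). A section on a nodal curve is a tuple of sections on the components whose values agree at Ramond nodes.

If the root is Ramond, evaluation there is surjective, and we let $W\subset W^+$ be its kernel. Otherwise we put $W=W^+$. For a plane or half-plane whose divisor has degree $n$ away from the root,

$$
\operatorname{rank}W=\lfloor n/5\rfloor. \tag{1}
$$

Suppose that each component $v$ with Ramond root carries a linear right inverse $\rho_v$ of evaluation at the root. We then get an isomorphism

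$$
W\cong\bigoplus_vW_v. \tag{2}
$$

To define it, extend an element of $W_v$ by zero towards the base and across NS nodes. Across Ramond nodes leading away from the base, extend it successively by the maps $\rho$. The same rule assembles a right inverse $\rho$ for the whole curve when its root is Ramond. These operations are associative. They are a linear version of the assembling operation of [BCT2, §4.1].

For a stable space of disks with boundary twists $b$ and interior twists $a$, including the root or end,

$$
5\operatorname{rank}W^+-\dim U=\sum(b-1)+2\sum(a-1). \tag{3}
$$

All integrals below are over moduli of the underlying curves, with no factor for automorphisms of $S$.

### 2.3 Orientations

Spaces of spheres and their Witten bundles carry complex orientations.

Orient a configuration space of boundary points $x_1>\dots>x_k$ and interior points by $dx_1\wedge\dots\wedge dx_k$ times the complex orientation. On a half-cylinder we use this only for odd $k$, when it depends only on the cyclic order.

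The same rule orients the space of real divisors with simple points. This orientation extends over divisors with multiple points. Indeed, for $w^2-aw+b$ with real roots $x_1>x_2$, or with roots $x\pm iy$ and $y>0$, we have respectively

$$
da\wedge db=(x_1-x_2)\,dx_1\wedge dx_2,\qquad da\wedge db=4y\,dx\wedge dy.
$$

We orient quotients by translation $x$, and by translation and dilation $\epsilon$, through

$$
o(\text{configurations})=dx\wedge o(\text{quotient}),\qquad
o(\text{configurations})=dx\wedge d\epsilon\wedge o(\text{quotient}). \tag{4}
$$

If $W$ has real rank $2j$ on a smooth disk, evaluation at $j$ distinct interior points identifies it with $\mathbb C^j$. The space of choices is connected, so this orients $W$.

If all summands in (2) have even real rank, then (2) preserves orientation. To see this, put $\frac12\operatorname{rank}_{\mathbb R}W_v$ evaluation points on each component $v$. The evaluation map is then block triangular, with orientation-preserving diagonal blocks.

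### 2.4 The Tessler–Zhao invariants

We recall the case $r=5$, $\mathfrak h=1$ of [TZ1, TZ2]. Consider trees $G$ whose vertices are marked disks, subject to these rules.

- Each edge pairs an interior point of twist $a\in\{0,1\}$ with a boundary point of twist $3-2a$.
- The unpaired points are $10m+3$ labelled boundary points of twist 1.
- No vertex is a *trivial disk*, meaning a disk with just one interior point and one boundary point.

Let $M_G$ be the product of the vertex moduli spaces, carrying the direct sum $W$ of their Witten bundles. It has dimension $10m$, and $W$ has rank $2m$.

An NS boundary node has twists $(2a,3-2a)$. Suppose that the side with the odd twist is not a trivial disk. Separate the two sides, and attach a trivial disk with interior twist $a$ to the even half-node. Pair its interior point with the odd half-node. The result lies on a face of another $M_{G'}$, where a paired interior point has reached the boundary. This *point insertion* pairs up all the NS faces.

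Gluing the paired faces gives a compact space $X_m$ with a bundle $W$. The remaining boundary $\partial X_m$ consists of curves with a Ramond boundary node or a contracted boundary.

By [TZ1], $W^{\oplus5}\to X_m$ has a relative orientation that is invariant under relabelling. We fix its overall sign so that it agrees with §2.3 on the one-vertex piece, rooted at the first marked point.

The invariant $N_m$ of [TZ2] is the Euler number of $W^{\oplus5}$ relative to positive boundary values on each summand. Only the nonvanishing of these five boundary values matters. Indeed, the relative Euler class is a product of five lifts of $e(W)$ to the cohomology of $(X_m,\partial X_m)$. Two lifts differ by a coboundary from $\partial X_m$, and such a coboundary has zero product with every relative class.

## 3. Light points and factorizing connections

### 3.1 The spaces

A *light component* of degree $n\ge1$ is a component of one of the four types with an effective divisor of degree $n$ away from the root and end, taken up to translation. For disks, the divisor is a real divisor on the double. Its points are unlabelled and may coincide. Thus light planes form $\mathbb C^{n-1}$ and light half-planes form $\mathbb R^{n-1}$.

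Let $Z_n$ be the space of chains of light cylinders of total degree $n$. This is the unlabelled Losev–Manin space [LM, Bl]. For odd $n$, let $R_n$ be the space of light half-cylinders followed by a possibly empty chain of light cylinders, of total degree $n$ on the double.

Smoothing a node by $z_{\rm parent}=qz_{\rm child}$, with $q\in\mathbb C$, gives orbifold charts. Both $Z_n$ and $R_n$ are compact oriented orbifolds without boundary. Here oddness of $n$ ensures that the half-cylinder never becomes empty.

A *clustered curve* is a stable curve with a light plane attached at every interior input and a light half-plane attached at every boundary input. The twist of an input is the degree of the attached component modulo 5. Using clustered curves of total degree $n$, define

$$
\begin{aligned}
A_n&=\{\text{light planes of degree }n\}\sqcup\{\text{clustered curves with plane base}\},\\
B_n&=\{\text{light half-planes of degree }n\}\sqcup\{\text{clustered curves with half-plane base}\},\\
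\mathbf Z_n&=(Z_n\times(0,1])\sqcup\{\text{clustered curves with cylinder base}\},\\
\mathbf R_n&=(R_n\times(0,1])\sqcup\{\text{clustered curves with half-cylinder base}\}.
\end{aligned}
$$

The coordinate $\lambda\in(0,1]$ is the unit of length for measuring clusters. We use $\mathbf Z_n$ for $n\equiv1\pmod5$, with end twist 0 and root twist 2. We use $\mathbf R_n$ for $n\equiv1\pmod{10}$, with end twist 1.

**Charts.** We use the balanced gluing parameters of [MW]. Fix a clustered curve. Normalize each coordinate $w_v$ by fixing one or two special points or, on a light component, the centre of mass of its divisor. Vary the remaining attaching points $p_v$ and the light divisors, and smooth the nodes by

$$
w_{\rm parent}=p_v+q_vw_v.
$$

Here $q_v\in\mathbb C$ for a plane $v$, and $q_v\ge0$ for a half-plane $v$. Nodes along the chain of cylinders keep their unconstrained parameters.

For a light component $\ell$, let $\lambda_\ell$ be the product of the $q_v$ over the non-base planes and half-planes on the path from the base to $\ell$, including $\ell$. Consider the set where all $\lambda_\ell$ equal a common $\lambda\ne0$, with $\lambda>0$ unless the base is a plane. We restrict $(q_v)$ to the closure $K$ of this set.

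For $\lambda\ne0$ the smoothed curve is light. In $A_n$ and $B_n$ we give it the coordinate $w_{\rm base}/\lambda$. In $\mathbf Z_n$ and $\mathbf R_n$ we record $\lambda$ as the extra coordinate. For $\lambda=0$ the smoothed curve is again clustered.

The parameters can be recovered from the positions and shapes of the clusters, so they give charts modulo finite automorphism groups. Transition maps are smooth and multiply each vanishing $q_v$ by a nonvanishing function.

The spaces are compact. Given a sequence of divisors, pass to a subsequence and group together the points whose distances stay bounded in the unit of length. The shapes of the groups converge to light components, and their centres converge to a stable curve unless the limit is already light.

We adjoin fifth roots of the smoothing parameters. Smooth functions and forms on a chart are restrictions from the ambient parameter space, and two forms are identified if they agree on each stratum. The bundle $W$ exists on that ambient space by §2.2. The charts are semialgebraic, so Stokes' theorem applies, with boundary given by the strata of codimension one.

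**Faces.** A *cut* $\Sigma$ is a set of non-base planes and half-planes that meets each path from the base to a light component exactly once. Put

$$
K_\Sigma=K\cap\{q_v=0\text{ for }v\in\Sigma\}.
$$

These sets cover $\{\lambda=0\}$.

On $K_\Sigma$ the parameters between the base and $\Sigma$ are unconstrained. Those beyond $v\in\Sigma$ satisfy exactly the conditions defining $K$ for the subtree at $v$. Indeed, any generic such choice is a limit of points of $K$, obtained by solving $\lambda_\ell=\lambda$ for the $q_v$ with $v\in\Sigma$. Thus, up to relabelling, $K_\Sigma$ is a chart of a product

$$
U\times\prod_iB_{n_i}\times\prod_jA_{m_j}. \tag{5}
$$

We call these products *faces*.

Let $\pi_\Sigma$ set $q_v=0$ for $v\in\Sigma$. It preserves $K$, because it is the limit of multiplying these parameters by a common positive number. The maps $\pi_\Sigma$ are commuting retractions onto the faces, and they send strata to strata. Stable spaces have the same structure, with one face $\{q_v=0\}$ for each node.

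### 3.2 Connections

**Lemma 4.** Smooth functions or forms on a collection of faces, agreeing on intersections, extend to the whole space. The same holds for sections of affine bundles, for metrics, and for metric connections. If the prescribed values of a section lie in an open subset with nonempty convex fibres, the extension can be taken in that subset.

*Proof.* In a chart, extend the given data $\alpha$ by

$$
\sum_{\mathcal S\ne\emptyset}(-1)^{|\mathcal S|-1}\Big(\prod_{\Sigma\in\mathcal S}\pi_\Sigma\Big)^*\alpha,
$$

where $\mathcal S$ runs over subcollections of the faces. On $K_\Sigma$ all terms except $\mathcal S=\{\Sigma\}$ cancel in pairs. Apply this in local frames, taken orthonormal in the case of connections. Open conditions persist near the faces. Now average over the finite chart groups and use a partition of unity. ∎

**Proposition 5.** On every stable space and on every $A_n$ and $B_n$, one can choose a metric and a metric connection on $W$, and a right inverse $\rho$ if the root is Ramond, with the following properties.

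1. The data are invariant under relabelling.
2. On each stratum, $\rho$ is assembled from the components, and (2) is an orthogonal direct sum of bundles with connection.

On $\mathbf Z_n$ and $\mathbf R_n$ there is a metric connection satisfying property 2 along $\lambda=0$.

*Proof.* Induct on dimension, first for stable spaces and then for $A_n$ and $B_n$. Property 2 prescribes the data on all faces. By associativity, the prescription on a closed face is assembled from the data on its factors, so it is smooth. The prescriptions agree on intersections because they come from one rule on strata.

Use Lemma 4 to extend first $\rho$, then the metric, and then the connection, averaging over relabellings at each step. For spheres take $\rho$ complex linear and the connection Hermitian. The last assertion is one more application of Lemma 4. ∎

Let $\chi$ be the Euler form of this connection, taken to be zero in odd rank, and put $\Omega=\chi^5$. On a face, $\Omega$ is the product of the forms $\Omega$ of the factors.

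Let $U^{\mathbb H}_{k,l}$ and $U^{\mathbb H/\mathbb Z}_{k,l}$ be the stable spaces of half-planes and half-cylinders with $k$ boundary inputs, $l$ interior inputs, and all twists equal to 1. Define

$$
Q(\alpha,\beta)=\sum_{k+2l\equiv2\ (10)}\frac{\alpha^l\beta^k}{l!\,k!}\int_{U^{\mathbb H}_{k,l}}\Omega,\qquad
P(\alpha,\beta)=\sum_{k+2l\equiv1\ (10)}\frac{\alpha^l\beta^k}{l!\,k!}\int_{U^{\mathbb H/\mathbb Z}_{k,l}}\Omega.
$$

By (4),

$$
Q=\alpha-\beta^2+\cdots,\qquad P=\beta+\cdots. \tag{6}
$$

The higher coefficients may depend on the connections. We will not need to compute them.

## 4. Positivity and the tree formula

The next lemma adapts the zero-placement argument of [BCT2, §3.2].

**Lemma 6.** On a smooth marked disk with a Ramond boundary point, some element of $W^+$ is positive at every Ramond boundary point.

*Proof.* The Ramond boundary points divide the boundary into $j\ge1$ arcs. Let $c\le j$ be the number of arcs that contain an odd number of points of odd twist. Then

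$$
\deg D\ge4j+c\ge5c,\qquad \deg D\equiv c\pmod2.
$$

The integer $\delta=(\deg D-8)/5$ therefore satisfies $\delta\ge c-1$ and $\delta\equiv c\pmod 2$. Hence $\delta-c$ is even and nonnegative.

Choose a real binary form $p$ of degree $\delta$ with one simple zero in each of those $c$ arcs, and with its other zeros in conjugate pairs. The section $pf^{-1/5}dw^{4/5}$ changes sign an even number of times along each arc. So it has the same sign at all Ramond boundary points. ∎

**Lemma 7.** On each stable space of disks there are a smooth section $\eta$ of $W^+$ and positive smooth functions $g_x$, one for each input $x$, with the following properties.

1. The value of $\eta$ is 1 at a Ramond root or a contracted boundary, and is $g_x$ at a Ramond boundary input $x$.
2. On a face $U_1\times U_2$, with $U_2$ attached at a boundary input $y$ of $U_1$, we have $\eta=(\eta_1,g_y\eta_2)$. The function $g_x$ restricts to $g_x$ for $x$ on $U_1$, and to $g_yg_x$ for $x$ on $U_2$.
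3. On trivial disks with interior twist 0 or 1, we have $g_x=1$.

*Proof.* Induct on dimension. The trivial disks in property 3 have zero-dimensional moduli and no Ramond points, so we may impose that property.

The rule in property 2 is associative, so it gives compatible data on the faces with a boundary node. If $y$ is Ramond, the two values at the node agree by property 1. The contracted-boundary face is disjoint from these faces, and there we take $\eta=\rho(1)$.

We must extend $\eta$ so that it has value 1 at a Ramond root and is positive at the Ramond boundary inputs. These conditions define an open, fibrewise convex subset of an affine bundle. The prescribed boundary values lie in it.

Away from the boundary, a curve has one disk component. There the fibre is nonempty by Lemma 6, since sections extend over sphere components by (2). So Lemma 4 extends $\eta$. This determines $g_x$ for Ramond boundary inputs, and Lemma 4 extends the other $g_x$. ∎

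Root each tree $G$ of §2.4 at the first marked point. The vertex containing that point is a half-plane. Any other vertex is a half-plane if it is paired to its parent through its own boundary point, and a half-cylinder if through its own interior point.

Give $W\to M_G$ the direct sum of the connections of Proposition 5. Faces paired by point insertion have the same factors, apart from a trivial disk of rank zero. So the connections agree on paired faces.

**Proposition 8.** $N_m=\sum_G\int_{M_G}\Omega$, where each piece has the relative orientation induced from $X_m$.

*Proof.* For a vertex $v$, let $\gamma_v$ be the product of the functions $g_x$ over the inputs through which the path from the root to $v$ passes. The sections $(\gamma_v\eta_v)_v$ agree on paired faces by Lemma 7. They define a section $\eta$ on $X_m$ that is positive at all Ramond boundary nodes and contracted boundaries.

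Let $\Theta$ be the Mathai–Quillen Thom form of $W$ [MQ]. It is closed, multiplicative for orthogonal sums of bundles with connection, and equal to $\chi$ on the zero section. On $X_m\times[0,\infty)$, with second coordinate $c$, put

$$
\Xi=\big((c\eta)^*\Theta\big)^5.
$$

Its integral over $X_m\times\{0\}$ is the claimed sum. Its integral over $X_m\times\{c\}$ tends to the relative Euler number $N_m$ as $c\to\infty$. Paired faces cancel in Stokes' theorem. It remains to show that $\Xi$ vanishes on $\partial X_m\times[0,\infty)$.

On a face with a Ramond boundary node, cut the whole tree of disks at that node. Call the side containing the root *near* and the other side *far*. By Proposition 5,

$$
W=W_{\rm near}\oplus W_{\rm far}
$$

as bundles with connection. The near component of $\eta$ is its restriction to the near side. By Lemma 7, it depends only on the near moduli space $M_{\rm near}$.

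So $\Xi$ has a factor of degree $5\operatorname{rank}W_{\rm near}$ pulled back from $M_{\rm near}\times[0,\infty)$. Sum (3) over the near side. Unpaired points of twist 1 contribute zero, the two ends of each edge cancel, and the Ramond half-node contributes 3. Hence

$$
5\operatorname{rank}W_{\rm near}=\dim M_{\rm near}+3,
$$

and that factor vanishes.

For a contracted boundary on a vertex $v$, let the far side consist of the sphere of $v$ and the descendants of $v$. The near side consists of the other vertices and the real line of values at the contracted boundary. Again the near component of $\eta$ depends only on the near moduli. Now $5\operatorname{rank}W_{\rm near}-\dim M_{\rm near}\ge5$, so the same argument applies. ∎

**Proposition 9.** Let $\alpha(s),\beta(s)$ be the unique power series without constant terms such that

$$
Q(\alpha,\beta)=0,\qquad P(\alpha,\beta)=s.
$$

Then $F'(s)=-\alpha(s)$.

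*Proof.* Existence and uniqueness follow from (6).

Each integral in Proposition 8 is a product over vertices. Suppose that $G$ has edges with twists $(0,3)$. A leaf of the forest formed by these edges has $5\operatorname{rank}W-\dim U=\pm2$ by (3), so $G$ contributes zero. A tree with a vertex of odd rank also contributes zero. The remaining trees have all twists equal to 1, and their vertices are among those counted by $P$ and $Q$.

We claim that on these trees the orientation of $X_m$ is $(-1)^{\#\text{edges}}$ times the product orientation. This holds for one vertex by convention. For an edge $e$, compare $G$ and $G/e$ along their paired faces. The orientations of $W$ agree by §2.3. All vertex spaces have even dimension, so the order of the factors is irrelevant. There are two cases.

- *The child is a half-plane, paired with an interior input $x+i\epsilon$.* That input contributes $dx\wedge d\epsilon$. In $G/e$, the inputs of the child form a cluster of size $\epsilon$ at $x$, with an even number of boundary points. By (4) the cluster contributes $dx\wedge d\epsilon\wedge o(U_{\rm child})$.
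- *The child is a half-cylinder, paired with a boundary input $x$.* Near the face, all inputs of the child form one boundary cluster, with an odd number of boundary points. The moduli space of the child is locally the space of such clusters modulo translation. Passing to $G/e$ replaces $dx$ by $dx\wedge o(U_{\rm child})$.

In both cases the two product orientations induce the same boundary orientation. Gluing therefore requires a change of sign, which proves the claim.

Let $\alpha$ be the exponential generating function of the subtrees that can be attached to an interior input, including the sign of the attaching edge. Define $\beta$ in the same way for a boundary input, allowing also an unpaired point of weight $s$. The excluded trivial disks are the term $\alpha$ of $Q$ and the term $\beta$ of $P$. Therefore

$$
\alpha=-\big(Q(\alpha,\beta)-\alpha\big),\qquad
\beta=s-\big(P(\alpha,\beta)-\beta\big),\qquad
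F'(s)=Q(\alpha,\beta)-\alpha.
$$

These are the asserted equations. ∎

## 5. Wall-crossing

Define

$$
\mu=\sum_{n\equiv1\ (5)}t^n\int_{A_n}\Omega,\qquad
\varphi=\sum_{n\equiv1\ (10)}u^n\int_{B_n}\Omega,
$$

$$
M=\sum_{n\equiv1\ (5)}t^n\int_{Z_n}e(W)^5,\qquad
L=\sum_{n\equiv1\ (10)}u^n\int_{R_n}e(W)^5.
$$

The twists on $Z_n$ and $R_n$ are those fixed in §3.1.

**Proposition 10.** $Q(\mu,\varphi)=0$, $\ P(\mu,\varphi)=L$, and $\mu=M$.

*Proof.* We apply Stokes' theorem to the closed form $\Omega$ on $B_n$ for $n\equiv2\pmod{10}$, on $\mathbf R_n$, and on $\mathbf Z_n$. In each case the boundary at $\lambda=0$ is the union of the faces (5), and $\Omega$ is a product on each face.

A face contributes only if the degree of the form equals the dimension on every factor. By (1), a factor $A_j$ or $B_j$ requires $5\lfloor j/5\rfloor=j-1$, that is, $j\equiv1\pmod5$. For $B_j$ the rank must also be even, so $j\equiv1\pmod{10}$. Thus all inputs of $U$ have twist 1.

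A contributing real cluster has odd degree. By (4) it is oriented as $dx\wedge o(B_j)$, where $x$ is its centre and $B_j$ has even dimension. Interior clusters have complex orientations. So the orientation of the space of divisors is the orientation of the configuration of centres times the orientations of the cluster spaces. Hence all contributing faces occur with their product orientation, up to one common sign.

Labelling the inputs of $U$ introduces the factor $1/(k!\,l!)$. An interior cluster of degree $j$ on a disk has degree $2j$ on the double, which accounts for the weight $t^j=u^{2j}$.

The space $B_n$ has no other boundary, so summing over $n$ gives $Q(\mu,\varphi)=0$. The other boundary of $\mathbf R_n$ is $R_n\times\{1\}$, which gives $P(\mu,\varphi)=L$. For $\mathbf Z_n$ we get

$$
M=\sum_{l\equiv1\ (5)}\frac{\mu^l}{l!}\int_{\overline{\mathcal M}_{0,l+2}}e(W)^5,
$$

with twists $0,2,1,\dots,1$. The integral equals 1 for $l=1$. For $l>1$ the bundle is pulled back by forgetting the point of twist zero, so the integral vanishes. ∎

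## 6. The light integrals

**Proposition 11.** $M=I_1/I_0$ and $L=\dfrac{d(T/I_0)}{d(I_1/I_0)}$.

*Proof.* We treat $Z_n$ and $R_n$ together. Put

$$
(Y,d,\nu)=(Z_n,\ n-1,\ n)\qquad\text{or}\qquad (Y,d,\nu)=(R_n,\ (n-1)/2,\ n/2).
$$

Then $\dim_{\mathbb R}Y=2d$.

**Step 1: line bundles.** Let $C$ be the chain of spheres at a point of $Y$, doubled in the real case, and let $D$ now denote its light divisor. If $C$ is smooth and $D=\{f(z)=0\}$, then $H^0(C,\mathcal O(D))$ is the direct sum of the lines

$$
\mathcal N_i=\mathbb C\cdot z^i/f,\qquad 0\le i\le n.
$$

These extend to line bundles on $Y$. Order the components of a chain starting from the end. Suppose that a component $v$ carries the polynomial $f_v$ and that the earlier components have total degree $p$. For $p\le i\le p+\deg f_v$, the line $\mathcal N_i$ restricts on $v$ to $\mathbb C\cdot z_v^{i-p}/f_v$. For other $i$ it restricts to zero. Taking $f=\prod_vf_v(z_v)$ in a smoothing chart verifies that these are the limits of the lines above.

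Put $x_i=c_1(\mathcal N_i)$. Evaluation at the two ends of the chain gives $x_0=x_n=0$. In the real case, conjugation gives $x_{n-i}=-x_i$.

For $1\le p\le d$, let $\Delta_p$ be the locus with a node after degree $p$. As oriented orbifolds,

$$
\Delta_p=Z_p\times Y',\qquad Y'=Z_{n-p}\ \text{ or }\ R_{n-2p}.
$$

On $\Delta_p$ we have $x_p=0$. The class $x_i$ restricts to $x_i$ on $Z_p$ for $i\le p$, and to $x_{i-p}$ on $Y'$ for $p\le i\le d+1$.

Multiplication of functions gives a map $\mathcal N_{p-1}\otimes\mathcal N_{p+1}\to\mathcal N_p^{2}$. It is an isomorphism off $\Delta_p$. Near a node $\xi\xi'=q$, the three generators are $\xi$, $\xi'$ and $1$ up to units, so the map is multiplication by $q$. With $h_i=x_i-x_{i+1}$, this gives

$$
[\Delta_p]=2x_p-x_{p-1}-x_{p+1}=h_p-h_{p-1}. \tag{7}
$$

**Step 2: the Witten bundle.** Let the end have twist $a\in\{0,1\}$. The complex Witten bundle is the sum of the lines $W_i$ spanned by

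$$
\big(z^i/f\big)^{1/5}(dz/z)^{4/5},\qquad 0<i<n,\quad i\equiv4-a\pmod5.
$$

The same description holds on chains. Since $dz/z$ trivializes the logarithmic canonical bundle, $W_i^{5}\cong\mathcal N_i$.

In the real case, projection identifies $W$ with $\bigoplus_{i\le d}W_i$. This preserves orientation: let the evaluation points of §2.3 merge at $z=0$, so that evaluation becomes a jet. In both cases $e(W)^5=e_a$, where

$$
e_a=\prod_{i\in\mathcal I_a}(x_i/5)^5,\qquad \mathcal I_a=\{1\le i\le d:\ i\equiv4-a \bmod 5\}.
$$

**Step 3: a top power.** Put $h=h_d$. Then $x_d=(\nu-d)h$. From $x_0=0$ and (7) we get

$$
\nu h=\sum_{p=1}^dp\,[\Delta_p].
$$

On $\Delta_p$ the class $h$ comes from $Y'$, which has dimension $2(d-p)$. After multiplying by $h^{d-1}$, only $p=1$ contributes. Since $Z_1$ and $R_1$ are positively oriented points, induction gives

$$
\int_{Z_n}h^{d}=\frac1{n!},\qquad \int_{R_n}h^d=\frac{2^d}{n!!}. \tag{8}
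$$

**Step 4: telescoping.** For $\kappa\in\{0,1\}$ and $0\le p\le d$, put

$$
E_p=h_p^\kappa\prod_{\substack{i\in\mathcal I_a\\ i<p}}\Big(\frac{x_p+(p-i)h_p}{5}\Big)^5\prod_{\substack{i\in\mathcal I_a\\ i\ge p}}\Big(\frac{x_i}5\Big)^5.
$$

Then $E_0=h_0^\kappa e_a$ and $E_d=h^\kappa\prod_{i\in\mathcal I_a}\big((\nu-i)h/5\big)^5$.

The class $E_{p-1}$ is obtained from the displayed expression for $E_p$ by replacing $h_p$ with $h_{p-1}$. By (7), $E_p-E_{p-1}$ is therefore $[\Delta_p]$ times a divided difference. Put

$$
r_p=\kappa+5\,\#\{i\in\mathcal I_a:i<p\},\qquad c_p=\prod_{i\in\mathcal I_a,\ i<p}\Big(\frac{p-i}5\Big)^5.
$$

On $\Delta_p$, where $x_p=0$, the divided difference is

$$
c_p\sum_{j+j'=r_p-1}h_{p-1}^{j}h_p^{j'}\prod_{i\in\mathcal I_a,\ i\ge p}(x_i/5)^5.
$$

Integration over $Z_p$ selects $j=p-1$. By (8),

$$
\int_Y(E_p-E_{p-1})=\frac{c_p}{p!}\int_{Y'}h_0^{\,r_p-p}\prod_{i\in\mathcal I_a,\ i\ge p}(x_{i-p}/5)^5, \tag{9}
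$$

where the right side is zero if $r_p<p$.

**Step 5: three cases.** Introduce the auxiliary series

$$
\Psi=\sum_{m\ge0}u^{10m+3}\int_{R_{10m+3}}h_0e_0.
$$

The table lists $\int_YE_d$, computed from (8), and every $p$ with $r_p\ge p$. The value $p=0$ stands for the term $\int_YE_0$. The last column names the series to which the integral over $Y'$ in (9) belongs.

| $Y$ | $(a,\kappa)$ | $\int_YE_d$ | $p$ | $c_p$ | series |
|---|---|---|---|---|---|
| $Z_{5m+1}$ | $(0,0)$ | $(2/5)_m^5/(5m+1)!$ | $5j$ | $(1/5)_j^5$ | $M$ |
| $R_{10m+3}$ | $(0,1)$ | $2((2m-1)!!)^5/(10m+3)!!$ | $5j$ | $(1/5)_j^5$ | $\Psi$ |
| | | | $5j+1$ | $(2/5)_j^5$ | $L$ |
| $R_{10m+1}$ | $(1,0)$ | $((2m-1)!!)^5/(10m+1)!!$ | $5j-1$ | $(1/5)_j^5$ | $\Psi$ |
| | | | $5j$ | $(2/5)_j^5$ | $L$ |

Sum (9) over $p$ and then over $m$. With a dot denoting $d/dt$, the three cases give

$$
I_1=I_0M,\qquad T=I_0\Psi+I_1L,\qquad \dot T=\dot I_0\Psi+\dot I_1L.
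$$

Eliminating $\Psi$ yields

$$
L=\frac{I_0\dot T-\dot I_0T}{I_0\dot I_1-\dot I_0I_1}=\frac{d(T/I_0)}{d(I_1/I_0)}.\qquad ∎
$$

## 7. Proofs of the main results

**Proof of Theorem 1.** Propositions 10 and 11 give $\mu=\tau$ and

$$
Q(\tau,\varphi)=0,\qquad P(\tau,\varphi)=\frac{d(T/I_0)}{d\tau}=s.
$$

By the uniqueness in Proposition 9, $\alpha(s)=\tau$. Hence $F'(s)=-\tau$.

It follows that $d(\tau s+F(s))=s\,d\tau=d(T/I_0)$. Both $\tau s+F(s)$ and $T/I_0$ vanish at $u=0$, so they are equal.

Finally, $F$ is odd and $F'(s)=-s^2+\cdots$. So the formal critical points are exactly $\pm s$, with critical values $\pm T/I_0=\mp\mathcal T^{\rm LG}/I_0^{\rm LG}$. ∎

**Proof of Corollary 2.** By [PSW],

$$
I_0^{\rm CY}F^{\rm CY}_{0,1}=2\sum_{d\text{ odd}}\frac{(5d)!!}{(d!!)^5}q^{d/2}.
$$

By [Wa, §3], as recalled in [AL, §2.3.3], this series continues to $\mathcal T^{\rm LG}+\mathcal T_c$. Now apply Theorem 1. ∎

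**Proof of Corollary 3.** The residue formula is Lagrange inversion applied to $F'(s)=-\tau$. Direct expansion gives

$$
T/I_0=\tfrac23\tau^{3/2}\Big(1+\Big(\tfrac1{45045}-\tfrac1{50000}\Big)\tau^5+\cdots\Big),
$$

and hence

$$
F(s)=-\tfrac13s^3+\tfrac23\Big(\tfrac1{45045}-\tfrac1{50000}\Big)s^{13}+\cdots.
$$

This gives $N_0$ and $N_1$.

Let $m\ge1$, and let $p\in[10m-3,10m+3]$ be prime. Write $T_j$ for the coefficient of $u^{10j+3}$ in $T$. Since $p>2m-1$, the number $T_m$ is not $p$-integral. The numbers $T_j$ with $j<m$ are $p$-integral. So are the first $m+1$ nonzero coefficients of $I_0$ and $I_1$, because $p>5m+1$.

Now use $F=T/I_0-s\tau$ and invert $s=u+\cdots$. This expresses the coefficient of $s^{10m+3}$ in $F$ as $T_m$ plus a polynomial over $\mathbb Z[1/2]$ in those $p$-integral coefficients. It is therefore not $p$-integral, and $N_m\ne0$.

Every prime $p\ge7$ lies in one of these intervals. The primes $7,17,29,37,47,59,67,79,89,97,107$ cover $1\le m\le11$. ∎
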